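\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title[Unions of Balls Centered in a Real Subspace]{A Characterization of the Real Subspaces on which Unions of Balls are Polynomially Convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a real affine subspace of $\CC^n$. We show that all finite unions of pairwise disjoint closed balls centered in $V$ are polynomially convex exactly when $V$ is isotropic for the standard K\"ahler form or is a complex line. If the K\"ahler form has small norm $\kappa$ on $V$, the relative gap between the balls that is needed to guarantee polynomial convexity has exact order $\kappa^2$.
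\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

This paper determines the real subspaces of $\CC^n$ in which the centers of disjoint balls can be placed freely without loss of polynomial convexity. Balls are closed and Euclidean, and $\omega$ is the standard K\"ahler form.

\begin{theorem}\label{th1}
For a real affine subspace $V\subset\CC^n$, the two conditions below are equivalent:
\begin{enumerate}[(i)]
\item every finite union of pairwise disjoint balls with centers in $V$ is polynomially convex;
\item $V$ is isotropic, that is, $\omega|_V=0$, or $V$ is a complex line.
\end{enumerate}
\end{theorem}

We also measure how (i) breaks down when an isotropic subspace is tilted. Let $\kappa(V)\in[0,1]$ be the maximum of $|\omega(u,v)|$ over vectors $u,v$ of length at most $1$ parallel to $V$. The \emph{relative gap} of a finite family of disjoint balls $B_j$ of radii $r_j$ is
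\begin{equation*}
\min_{j\neq k}\frac{\dist(B_j,B_k)}{\max(r_j,r_k)}.
\end{equation*}

\begin{theorem}\label{th2}
There are absolute constants $\kappa_0,c_0>0$ and a constant $C=C(n)$ such that, for every real affine subspace $V\subset\CC^n$ with $0<\kappa:=\kappa(V)\leq\kappa_0$,
\begin{enumerate}[(a)]
\item every finite family of balls centered in $V$ with relative gap greater than $C\kappa^2$ has polynomially convex union;
\item there is a family of $O(\kappa^{-1}\log(1/\kappa))$ balls centered in $V$, with relative gap at least $c_0\kappa^2$, whose union is not polynomially convex.
\end{enumerate}
\end{theorem}

The subject goes back to Kallin \cite{Ka}, who proved that three disjoint balls always have polynomially convex union, while three disjoint polydiscs need not. Other triples of convex sets with nontrivial hull were found by Kytmanov and Khudaiberganov \cite{KK} and by Backlund and F\"allstr\"om \cite{BF}. For an arbitrary number of balls, the basic positive result is due to Khudaiberganov \cite{Kh} (see also Smirnov and Chirka \cite{SC}): condition (i) holds for $V=\RR^n$, and hence for every isotropic subspace. Nemirovski \cite{Ne} deduced from the work of Duval and Sibony \cite{DS} that every finite union of disjoint balls is rationally convex, and he recalls there the old problem of whether every such union is polynomially convex.

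Theorem~\ref{th1} contains a negative answer to that problem, and it gives the exact range of Khudaiberganov's theorem. In that theorem $\RR^n$ cannot be replaced by any totally real subspace which is not isotropic, however close to an isotropic one it may be. The failure occurs already with centers in a real $2$-plane and with balls of only two sizes.

The implication (i)$\Rightarrow$(ii) is proved in Section~\ref{sec:3}. It follows from Proposition~\ref{prp:1}, which produces a hull from one large ball and a necklace of small balls along a curve transverse to the complex tangents of a concentric sphere. An analytic disc with boundary in a disjoint union of balls lies in one of the balls, so the hull cannot come from such discs. We attach instead a Hartogs figure to each small ball. The boundaries of its discs cross the gap to the large ball in two places, and these crossings lie inside the two neighboring figures. Since the necklace is closed, the maximum principle puts all the figures in the hull at once. The same proposition applies to centers on a curved submanifold (Corollary~\ref{cor:1}). In Section~\ref{sec:4} we prove Theorem~\ref{th2}(a), by adding a correction to the quadratic polynomial of Kallin and Khudaiberganov. The implication (ii)$\Rightarrow$(i), which is not new, is recovered there.

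Section~\ref{sec:5} contains the examples that prove Theorem~\ref{th2}(b), and an example concerning an extension of Khudaiberganov's theorem proposed in \cite{Go}. All our examples use many balls, and they do not decide whether the union of four disjoint balls is always polynomially convex.

\section{Preliminaries}\label{sec:2}

We write $B(a,r)$ for the closed ball with center $a$ and radius $r$. The \emph{polynomial hull} of a compact set $K\subset\CC^n$ is
\begin{equation*}
\widehat K=\{z\in\CC^n: |P(z)|\leq\max_K|P|\text{ for every holomorphic polynomial }P\},
\end{equation*}
and $K$ is \emph{polynomially convex} if $\widehat K=K$.

Put $\ip{z}{w}=\sum z_k\bar w_k$ and $\omega(z,w)=\im\ip{w}{z}$. The Euclidean scalar product is $z\cdot w=\re\ip{z}{w}$. If $e_1,e_2$ are orthonormal for this scalar product, then $\ip{e_2}{e_1}=i\omega(e_1,e_2)$. Hence $|\omega(e_1,e_2)|\leq1$, with equality exactly when $e_1,e_2$ span a complex line over $\RR$. The unit circle in their real span satisfies
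\begin{equation}\label{eq:circle}
\gamma(t)=e_1\cos t+e_2\sin t,\qquad |\gamma'|=1,\qquad \ip{\gamma'}{\gamma}=i\omega(e_1,e_2).
\end{equation}
Since $\omega$ is alternating, a positive maximum $\kappa(V)$ is attained on an orthonormal pair.

Positive results will be deduced from Kallin's separation lemma \cite{Ka}, \cite[Section 1.6]{St}.

\begin{lemma}[Kallin]\label{lem:kallin}
Let $K_1,K_2\subset\CC^n$ be polynomially convex compact sets. If there is a polynomial $P$ such that $P(K_1)$ and $P(K_2)$ have disjoint polynomial hulls in $\CC$, then $K_1\cup K_2$ is polynomially convex.
\end{lemma}

By Taylor approximation, the lemma applies whenever an entire function $P$ satisfies $\max_{K_1}\re P<\min_{K_2}\re P$.

Hulls will be detected by the next form of the maximum principle. Let $R\subset\CC$ be a closed rectangle. By a \emph{curve over $R$} we mean a family of finite sets
\begin{equation*}
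\Sigma_\zeta=\{f(\zeta,w): w\in\CC,\ F(w)=G(\zeta)\}\subset\CC^n,\qquad\zeta\in R,
\end{equation*}
where $f:\CC^2\to\CC^n$ is a complex affine map, $F$ and $G$ are polynomials, and $F$ is monic of positive degree. For $F(w)=w$ this is an analytic disc.

\begin{lemma}\label{lem:max}
Let $K,S\subset\CC^n$ be nonempty compact sets. Suppose that for each $p\in S$ there is a curve $\Sigma$ over a rectangle $R$ such that
\begin{enumerate}[(1)]
\item $p\in\Sigma_\zeta$ for some interior point $\zeta$ of $R$;
\item $\Sigma_\zeta\subset K\cup S$ for every $\zeta\in\partial R$;
\item $\Sigma_\zeta\subset K$ for some $\zeta\in\partial R$.
\end{enumerate}
Then $S\subset\widehat K$.
\end{lemma}

\begin{proof}
Otherwise there is a polynomial $P$ with $\mu:=\max_S|P|>\max_K|P|$. Choose $p\in S$ with $|P(p)|=\mu$, let $\Sigma$ be the corresponding curve, and put $\phi(\zeta)=\max_{\Sigma_\zeta}|P|$. The function $\phi$ is continuous on $R$. Outside a finite set it is locally the maximum of the moduli of finitely many holomorphic functions, so it is subharmonic in the interior of $R$. By (2), $\phi\leq\mu$ on $\partial R$, and by (1), $\phi\geq\mu$ at an interior point. Thus $\phi\equiv\mu$, which contradicts (3).
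\end{proof}

Both of our constructions use the same planar picture. Given $1/2<b<1$ and $0<c<1$, set
\begin{align*}
R&=\{-2\leq\re\zeta\leq c,\ |\im\zeta|\leq b\},\\
T&=\{-3/2\leq\re\zeta\leq c/2,\ |\im\zeta|\leq1/2\}.
\end{align*}
Then $T$ lies in the interior of $R$. The boundary of $R$ is the union of the four compact sets
\begin{gather*}
\Gamma_{\rm left}=\partial R\cap\{\re\zeta\leq-5/4\},\qquad
\Gamma_{\rm right}=\partial R\cap\{\re\zeta\geq0\},\\
\Gamma_\pm=[-5/4,0]\pm ib.
\end{gather*}
As $0<1-b<1/2$, we have
\begin{equation}\label{eq:legs}
\Gamma_+-i\subset\operatorname{int}T,\qquad \Gamma_-+i\subset\operatorname{int}T.
\end{equation}

\begin{lemma}\label{lem:runge}
For each $\ee>0$ there is a polynomial $g$ with $|g|\geq1/2$ on $T$ and $|g|\leq\ee$ on the arc $\Lambda=\Gamma_+\cup\Gamma_{\rm right}\cup\Gamma_-$.
\end{lemma}

\begin{proof}
The sets $T$ and $\Lambda$ are disjoint, and their union has connected complement. Apply Runge's theorem to the function equal to $1$ near $T$ and to $0$ near $\Lambda$.
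\end{proof}

\section{The Necessary Condition for Polynomial Convexity}\label{sec:3}

The implication (i)$\Rightarrow$(ii) of Theorem~\ref{th1} is a consequence of a statement about arbitrary closed curves in the sphere.

\begin{proposition}\label{prp:1}
Let $\gamma$ be a closed embedded $C^1$ curve in the unit sphere of $\CC^n$ such that
\begin{equation}\label{eq:transverse}
0<|\ip{\gamma'}{\gamma}|<|\gamma'|
\end{equation}
at every point. Then there are a ball centered at the origin and finitely many congruent balls centered on $\gamma$, all pairwise disjoint, whose union $K$ is not polynomially convex. Moreover, $\widehat K\setminus K$ has nonempty interior.
\end{proposition}

The first inequality in \eqref{eq:transverse} says that $\gamma$ is transverse to the complex tangents of the sphere. The second says that it is nowhere tangent to a Hopf circle. We shall deduce from the proposition the following extension of (i)$\Rightarrow$(ii).

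\begin{corollary}\label{cor:1}
Let $M\subset\CC^n$ be a connected smooth real submanifold. If every finite union of pairwise disjoint balls centered on $M$ is polynomially convex, then $M$ is isotropic or is an open subset of a complex line.
\end{corollary}

\begin{lemma}\label{lem:plane}
A real linear subspace $V\subset\CC^n$ which is neither isotropic nor a complex line contains an orthonormal pair $e_1,e_2$ with $0<|\omega(e_1,e_2)|<1$.
\end{lemma}

\begin{proof}
If $\dim V=2$, any orthonormal basis will do. If $\dim V\geq3$, choose a unit vector $e_1\in V$ with $\omega(e_1,\cdot)|_V\neq0$. The orthogonal complement of $e_1$ in $V$ has dimension at least $2$, and $\omega(e_1,\cdot)$ is a nonzero linear form on it. Such a form takes arbitrarily small positive values on unit vectors.
\end{proof}

Lemma~\ref{lem:plane}, formula \eqref{eq:circle} and Proposition~\ref{prp:1} together give (i)$\Rightarrow$(ii).

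\begin{proof}[Proof of Proposition~\ref{prp:1}]
\emph{Step 1: the balls.} The number $\ip{\gamma'}{\gamma}$ is purely imaginary and never zero. We may therefore parametrize $\gamma$ by $\RR/L\ZZ$, for some $L>0$, so that $\ip{\gamma'}{\gamma}=i$. Then
\begin{equation*}
\gamma'=i\gamma+v,\qquad\ip{v}{\gamma}=0,
\end{equation*}
and $|\gamma'|>1$ by \eqref{eq:transverse}. Fix numbers $r,b$ and then $c,\ee\in(0,1)$ with
\begin{equation*}
\tfrac12<b<r<1,\qquad 2r<\min|\gamma'|,\qquad b^2+c^2+\ee^2\leq r^2.
\end{equation*}
Let $R,T,\Lambda$ be the corresponding sets from Section~\ref{sec:2}, and put $A=2+\max|v|$. By Lemma~\ref{lem:runge}, fix a polynomial $g$ with $|g|\geq1/2$ on $T$ and $|g|\leq\ee/(2A)$ on $\Lambda$.

Now let $N$ be a large integer. Put $h=L/N$, $\gamma_j=\gamma(jh)$ and $v_j=v(jh)$ for $j\in\ZZ/N\ZZ$, and define
\begin{equation*}
K=B(0,1-h)\cup\bigcup_j B(\gamma_j,rh).
\end{equation*}
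The small balls miss the large one because $r<1$. Since $\gamma'$ is uniformly continuous and $2r<\min|\gamma'|$, there is $\delta>0$ such that $|\gamma(s)-\gamma(t)|>2r\dist(s,t)$ when $0<\dist(s,t)\leq\delta$. When $\dist(s,t)\geq\delta$, the quantity $|\gamma(s)-\gamma(t)|$ has a positive lower bound, because $\gamma$ is embedded. So the small balls are pairwise disjoint for large $N$.

\smallskip
\noindent\emph{Step 2: the set $S$.} Let $\gamma_j^\perp$ be the Hermitian orthogonal complement of $\gamma_j$. Consider the complex affine isomorphisms
\begin{equation*}
\Phi_j:\CC\times\gamma_j^\perp\to\CC^n,\qquad\Phi_j(\zeta,w)=(1+h\zeta)\gamma_j+hw,
\end{equation*}
and set
\begin{equation*}
S_j=\Phi_j\bigl(T\times\{|w|\leq A\}\bigr),\qquad S=\bigcup_jS_j.
\end{equation*}
For real $\zeta\in(-1,-r)$, the point $\Phi_j(\zeta,0)$ is interior to $S$. Its norm lies strictly between $1-h$ and $1-rh$, so it is not in $K$. It therefore suffices to show that $S\subset\widehat K$.

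We need to compare neighboring charts. Uniformly in $j$, as $h\to0$,
\begin{equation*}
\gamma_{j\pm1}=\gamma_j\pm h(i\gamma_j+v_j)+o(h).
\end{equation*}
Hence $\Phi_j(\zeta,w)=\Phi_{j\pm1}(\zeta',w')$ implies
\begin{equation*}
\zeta'\gamma_{j\pm1}+w'=(\zeta\mp i)\gamma_j+(w\mp v_j)+o(1).
\end{equation*}
Take the components along $\gamma_{j\pm1}$ and orthogonal to it. Since $\gamma_{j\pm1}-\gamma_j=o(1)$, we get
\begin{equation}\label{eq:transition}
\zeta'=\zeta\mp i+o(1),\qquad |w'|=|w\mp v_j|+o(1),
\end{equation}
uniformly in $j$ and for $(\zeta,w)$ bounded.

\smallskip
\noindent\emph{Step 3: the discs.} Let $p=\Phi_j(\zeta_0,w_0)\in S_j$. Put $\xi=w_0/g(\zeta_0)$, so that $|\xi|\leq2A$, and consider the analytic disc
\begin{equation*}
z(\zeta)=\Phi_j(\zeta,w(\zeta)),\qquad w(\zeta)=g(\zeta)\xi,\qquad\zeta\in R.
\end{equation*}
It passes through $p$ at the interior point $\zeta_0$. We have $|w|\leq2A\max_R|g|$ on $R$ and $|w|\leq\ee$ on $\Lambda$, and these bounds do not depend on $N$ or $p$. For large $N$ the boundary of the disc behaves as follows.
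\begin{itemize}
\item On $\Gamma_{\rm left}$,
\begin{equation*}
|z|^2=1+2h\re\zeta+h^2(|\zeta|^2+|w|^2)\leq1-\tfrac52h+O(h^2)\leq(1-h)^2,
\end{equation*}
so $z$ lies in the large ball.
\item On $\Gamma_{\rm right}$, we have $|z-\gamma_j|^2\leq h^2(b^2+c^2+\ee^2)\leq r^2h^2$, so $z$ lies in $B(\gamma_j,rh)$.
\item On $\Gamma_\pm$, write $z=\Phi_{j\pm1}(\zeta',w')$. By \eqref{eq:legs} and \eqref{eq:transition}, $\zeta'\in T$ and $|w'|\leq1+\max|v|+o(1)\leq A$. So $z$ lies in $S_{j\pm1}$.
\end{itemize}
Lemma~\ref{lem:max} now gives $S\subset\widehat K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1}]
Let $a\in M$ and let $\Pi\subset T_aM$ be a real $2$-plane. Choose a smooth embedding $\psi$ of a neighborhood of $0\in\RR^2=\CC$ into $M$, such that $\psi(0)=a$ and $d\psi_0$ is an isometry onto $\Pi$. As $s\to0^+$, the maps $\psi_s(u)=(\psi(su)-a)/s$ converge to $d\psi_0$ in $C^1$ on $\{|u|\leq2\}$. By the implicit function theorem there are $2\pi$-periodic functions $\lambda_s$, tending to $1$ in $C^1$, such that
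\begin{equation*}
\gamma_s(t)=\psi_s(\lambda_s(t)e^{it})
\end{equation*}
lies in the unit sphere. These closed curves are embedded, they converge in $C^1$ to the unit circle of $\Pi$, and $a+s\gamma_s\subset M$. If some $\gamma_s$ satisfied \eqref{eq:transverse}, the images under $z\mapsto a+sz$ of the balls of Proposition~\ref{prp:1} would contradict the hypothesis. So no $\gamma_s$ satisfies \eqref{eq:transverse}.

By \eqref{eq:circle} and Lemma~\ref{lem:plane}, it follows that each $T_aM$ is isotropic or is a complex line. These two conditions are closed and exclude each other. As $M$ is connected, it is isotropic or it is a complex curve.

Suppose that $M$ is a complex curve which is not contained in a line. Then we can choose $a$ and a holomorphic $\psi$ as above with $\psi'(0)\wedge\psi''(0)\neq0$, the exterior product being taken over $\CC$. For small $s$ the first inequality in \eqref{eq:transverse} holds for $\gamma_s$, since it holds for the limit circle. Furthermore,
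\begin{equation*}
(\psi(u)-a)\wedge\psi'(u)=\tfrac12u^2\,\psi'(0)\wedge\psi''(0)+O(|u|^3)
\end{equation*}
is nonzero for small $u\neq0$. Thus $\gamma_s$ and $\gamma_s'$ are linearly independent over $\CC$, and the second inequality in \eqref{eq:transverse} is the strict Cauchy--Schwarz inequality. This is a contradiction.
\end{proof}

\begin{remark}
The converse of Corollary~\ref{cor:1} fails for curved submanifolds, since any finite set of centers lies on a smooth arc, and arcs are isotropic.
\end{remark}

\section{The Sufficient Condition for Polynomial Convexity}\label{sec:4}

Suppose first that $V$ is a complex line, which we may take to be the $z_1$-axis. The function $z_1$ maps disjoint balls centered in $V$ onto disjoint discs. Finite unions of disjoint discs are polynomially convex in $\CC$, so condition (i) of Theorem~\ref{th1} follows from Lemma~\ref{lem:kallin} by induction on the number of balls.

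The isotropic case of (ii)$\Rightarrow$(i), which is Khudaiberganov's theorem, is the case $\kappa=0$ of the next proposition. The case $\kappa>0$ gives Theorem~\ref{th2}(a).

\begin{proposition}\label{prp:2}
There is a constant $C=C(n)$ with the following property. Let $V\subset\CC^n$ be a real affine subspace with $\kappa:=\kappa(V)\leq1/4$. Then every finite family of balls centered in $V$ with relative gap greater than $C\kappa^2$ has polynomially convex union.
\end{proposition}

As in \cite{Ka} and \cite{Kh}, we separate a largest ball from the others. For $\kappa=0$ this is done by the complexification $Q$ of the Euclidean quadratic form of $V$. That separation is degenerate when a neighboring ball has the same radius, and the tilt of $V$ then produces a linear error term which is too large for our purpose. The number of neighbors of comparable radius is bounded, so we can cancel these terms by interpolation.

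\begin{proof}
By induction and Lemma~\ref{lem:kallin}, it is enough to separate a largest ball $B_0$ from the union of the other balls by the real part of an entire function. After a translation and a dilation, $V$ is a linear subspace, $B_0=B(0,1)$, and the other balls are $B_j=B(a_j,r_j)$ with $a_j\in V$ and $r_j\leq1$. Put
\begin{equation*}
\rho_j=|a_j|-r_j>1+C\kappa^2,\qquad d_j=a_j/|a_j|,\qquad p_j=\rho_jd_j.
\end{equation*}
Thus $p_j$ is the point of $B_j$ nearest to the origin. The constants $C_1,C_2$ below depend only on $n$, and not on $C$.

\smallskip
\noindent\emph{Step 1: the quadratic form.} Since $\kappa<1$, we have $V\cap iV=\{0\}$. Add to $V$ the real span of a Hermitian orthonormal basis of $(V+iV)^\perp$. This does not change $\kappa$, so we may assume $\CC^n=V\oplus iV$. Write $z=x+iy$ with $x,y\in V$. Then
\begin{equation}\label{eq:norm}
|z|^2=|x|^2+|y|^2-2\omega(x,y)\geq\tfrac34(|x|^2+|y|^2).
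\end{equation}
In particular, all the balls lie in the convex tube $U=\{|y|\leq2\}$. Let $Q$ be the holomorphic quadratic form with $Q(x)=|x|^2$ on $V$, so that $\re Q(z)=|x|^2-|y|^2$.

Let $z\in B_j$ and put $u=x-p_j$. As $a_j=p_j+r_jd_j$, the inequality $|z-a_j|\leq r_j$ reads
\begin{equation}\label{eq:ball}
|z-p_j|^2\leq2r_j\bigl(u\cdot d_j-\omega(d_j,y)\bigr).
\end{equation}
We also have $\re Q(z)=\rho_j^2+2\rho_j\,u\cdot d_j+|u|^2-|y|^2$. Therefore, on $B_j$,
\begin{equation}\label{eq:Q}
\re Q(z)\geq\rho_j^2+\frac{\rho_j}{r_j}|z-p_j|^2+|u|^2-|y|^2+2\omega(p_j,y).
\end{equation}

\smallskip
\noindent\emph{Step 2: the correction.} Let $J$ be the set of indices $j\neq0$ with $\rho_j<2r_j$. For $j\in J$ we have $\rho_j<2$ and $r_j>1/2$, so $B_j$ contains $B(p_j+d_j/2,1/2)$. The nearest point projection onto $B_0$ is $1$-Lipschitz, which gives $|d_j-d_k|\leq|p_j-p_k|$. Since the balls are disjoint,
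\begin{equation*}
1<|p_j-p_k|+\tfrac12|d_j-d_k|\leq\tfrac32|p_j-p_k|
\end{equation*}
for distinct $j,k\in J$. The points $p_j$, $j\in J$, are thus $2/3$-separated in $B(0,2)$, and their number is bounded in terms of $n$.

For $j\in J$, let $\ell_j$ be the complex linear form on $\CC^n$ which equals $2\omega(p_j,\cdot)$ on $V$. By \eqref{eq:norm}, its norm is $O(\kappa)$. Define the entire functions
\begin{equation*}
H(z)=\sum_{j\in J}\ell_j(z-p_j)\,e^{-Q(z-p_j)}\prod_{k\in J\setminus\{j\}}\frac{Q(z-p_k)}{|p_j-p_k|^2},\qquad P=Q+iH.
\end{equation*}
The function $H$ is real on $V$. Since $Q$ vanishes to second order at the origin, $H(p_j)=0$ and $dH(p_j)=\ell_j$ for $j\in J$. On $U$ we have $|e^{-Q(z-p_j)}|\leq e^{4-|x-p_j|^2}$. This factor is multiplied by a polynomial in $z-p_j$ of bounded degree with coefficients $O(\kappa)$. Hence the first and second derivatives of $H$ are $O(\kappa)$ on all of $U$, with constants depending only on $n$. It follows that, for $z\in U$,
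\begin{gather}
|\im H(z)|\leq C_1\kappa|y|,\label{eq:H1}\\
|\im H(z)-2\omega(p_j,y)|\leq C_1\kappa|z-p_j|^2\qquad(j\in J).\label{eq:H2}
\end{gather}

\smallskip
\noindent\emph{Step 3: the separation.} We estimate $\re P=\re Q-\im H$. On $B_0$ we have $|x|\leq2$, so \eqref{eq:norm} and \eqref{eq:H1} give
\begin{equation*}
\re P\leq1-2|y|^2+(4+C_1)\kappa|y|\leq1+\tfrac18(4+C_1)^2\kappa^2.
\end{equation*}

Let $j\neq0$ and $j\notin J$. Then $\rho_j/r_j\geq\max(2,\rho_j)$, and by \eqref{eq:norm},
\begin{equation*}
\frac{\rho_j}{r_j}|z-p_j|^2-|y|^2\geq\Bigl(\frac{3\rho_j}{4r_j}-1\Bigr)|y|^2\geq\frac{\rho_j}{4}|y|^2.
\end{equation*}
From \eqref{eq:Q} and \eqref{eq:H1} we obtain, on $B_j$,
\begin{equation*}
\re P\geq\rho_j^2+\rho_j\Bigl(\tfrac14|y|^2-(2+C_1)\kappa|y|\Bigr)\geq\rho_j^2-(2+C_1)^2\rho_j\kappa^2.
\end{equation*}

Finally let $j\in J$. On $B_j$, inequality \eqref{eq:ball} gives $|z-p_j|^2\leq2|u|+4\kappa$. Using $\rho_j/r_j\geq1$ together with \eqref{eq:norm}, \eqref{eq:Q} and \eqref{eq:H2}, we find
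\begin{align*}
\re P&\geq\rho_j^2+2|u|^2-2\omega(u,y)-C_1\kappa|z-p_j|^2\\
&\geq\rho_j^2+2|u|^2-(4+2C_1)\kappa|u|-4C_1\kappa^2\\
&\geq\rho_j^2-\bigl(\tfrac12(2+C_1)^2+4C_1\bigr)\kappa^2.
\end{align*}

So there is $C_2$ such that $\re P\leq1+C_2\kappa^2$ on $B_0$, while $\re P\geq\rho_j(\rho_j-C_2\kappa^2)$ on every other ball $B_j$. If $C=2C_2$, the second bound is strictly greater than the first, as required.
\end{proof}

\section{Examples}\label{sec:5}

\subsection{Unions with Relative Gap of Order $\kappa^2$}
The following proposition implies Theorem~\ref{th2}(b), since $V$ contains a plane on which $\kappa(V)$ is attained.

\begin{proposition}\label{prp:3}
There are absolute constants $0<\kappa_0\leq1/4$ and $c_0>0$ with the following property. Let $\Pi\subset\CC^n$ be a real $2$-plane through the origin with $0<\kappa:=\kappa(\Pi)\leq\kappa_0$. Then there are $O(\kappa^{-1}\log(1/\kappa))$ balls centered in $\Pi$, of radii at most $1$ and at mutual distances at least $c_0\kappa^2$, whose union is not polynomially convex.
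\end{proposition}

The constants in the proof of Proposition~\ref{prp:1} deteriorate as $\kappa\to0$, because the distance between consecutive small balls is about $1/\kappa$ times their radius. To keep the constants uniform, we replace each small ball by a cluster of about $\log(1/\kappa)$ balls, and each disc by a curve with one sheet for every ball of the cluster.

\begin{proof}
\emph{Step 1: the balls.} Let $\gamma$ be the unit circle \eqref{eq:circle} of $\Pi$, oriented so that $\ip{\gamma'}{\gamma}=i\kappa$. Put $q=\sqrt{1-\kappa^2}$ and $\nu=(\gamma'-i\kappa\gamma)/q$. For each $t$, the vectors $\gamma(t),\nu(t)$ form a Hermitian orthonormal basis of $\Pi+i\Pi$, and
\begin{equation}\label{eq:frame}
\gamma(t+s)=(\cos s+i\kappa\sin s)\,\gamma(t)+q\sin s\;\nu(t).
\end{equation}

Take $b=0.55$ and $c=0.1$ in the definition of $R$ and $T$. Fix a polynomial $g$ with $|g|\geq1/2$ on $T$ and $|g|\leq1/1800$ on $\Lambda$, and put $A=1+6\max_R|g|$. These data do not depend on $\kappa$. Let $\eta_0\in(0,1)$ be a small absolute constant, to be specified in Step~3, and set
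\begin{equation*}
N=\Bigl\lceil\frac{2\pi}{\eta_0\kappa}\Bigr\rceil,\qquad\tau=\frac{2\pi}{N},\qquad\eta=\frac\tau\kappa,\qquad h=\kappa\tau,\qquad m=\lceil\log(1/\kappa)\rceil.
\end{equation*}
Then $\eta_0/2\leq\eta\leq\eta_0$, $h=\eta\kappa^2$ and $\tau^2=\eta h$. Choose $\kappa_0$ so small that $\kappa m\leq1/60$ whenever $\kappa\leq\kappa_0$. For $j\in\ZZ/N\ZZ$ and $1\leq k\leq m$, let
\begin{equation*}
s_k=\frac{k}{10m},\qquad a_{jk}=\gamma(j\tau+s_k\tau),
\end{equation*}
and define
\begin{equation*}
K=B(0,1-h)\cup\bigcup_{j,k}B\bigl(a_{jk},\tfrac45h\bigr).
\end{equation*}
There are $1+Nm=O(\kappa^{-1}\log(1/\kappa))$ balls. Distinct centers $a_{jk}$ are at distance at least $\tau/(20m)\geq3h$, and each small ball is at distance $h/5$ from the large one. So all mutual distances between the balls are at least $c_0\kappa^2$, where $c_0=\eta_0/10$.

\smallskip
\noindent\emph{Step 2: the set $S$ and the clusters.} With $\gamma_j=\gamma(j\tau)$ and $\nu_j=\nu(j\tau)$, define affine isomorphisms $\Phi_j:\CC^2\to\Pi+i\Pi$ and compact sets by
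\begin{equation*}
\Phi_j(\zeta,w)=(1+h\zeta)\gamma_j+\tau w\nu_j,\qquad S_j=\Phi_j\bigl(T\times\{|w|\leq2\}\bigr),
\end{equation*}
and let $S=\bigcup_jS_j$. The point $(1-0.9h)\gamma_j$ lies in $S\setminus K$, so it suffices to prove that $S\subset\widehat K$.

By \eqref{eq:frame}, $a_{jk}=\Phi_j(\zeta_k,w_k)$, where
\begin{equation*}
|\zeta_k|\leq s_k+\tfrac12\eta s_k^2\leq0.11,\qquad w_k=\frac{q\sin(s_k\tau)}{\tau}.
\end{equation*}
The numbers $w_k$ lie in $[0,1/10]$ and are $1/(20m)$-separated. Put $F(w)=\prod_{k=1}^m(w-w_k)$. We claim that
\begin{equation}\label{eq:lemniscate}
|F(w)|\leq300^{-m}\quad\Longrightarrow\quad\min_k|w-w_k|<\kappa/10.
\end{equation}
Indeed, list the distances $|w-w_k|$ in increasing order as $\delta_1\leq\dots\leq\delta_m$. A disc of radius $\delta_l$ contains $l$ of the points $w_k$, so $\delta_l\geq(l-1)/(40m)$. If $\delta_1\geq\kappa/10$, then the inequalities $m!\geq(m/e)^m$ and $\kappa\geq e^{-m}$ give
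\begin{equation*}
|F(w)|\geq\frac{\kappa}{10}\,\frac{(m-1)!}{(40m)^{m-1}}=\frac{4\kappa\,m!}{(40m)^m}\geq4(40e^2)^{-m}>300^{-m}.
\end{equation*}
This proves \eqref{eq:lemniscate}.

\smallskip
\noindent\emph{Step 3: the curves.} Let $p=\Phi_j(\zeta_*,w_*)\in S_j$. Put $\xi=F(w_*)/g(\zeta_*)^m$, so that $|\xi|\leq6^m$. The curve over $R$ given by
\begin{equation*}
\Sigma_\zeta=\{\Phi_j(\zeta,w):F(w)=\xi g(\zeta)^m\}
\end{equation*}
satisfies $p\in\Sigma_{\zeta_*}$. Let $z=\Phi_j(\zeta,w)\in\Sigma_\zeta$ with $\zeta\in\partial R$. Then $|F(w)|\leq(6|g(\zeta)|)^m$, and so $|w|\leq A$. If $\zeta\in\Lambda$, then \eqref{eq:lemniscate} gives an index $k$ with $|w-w_k|<\kappa/10$, and in particular $|w|\leq1/5$.

Suppose $\zeta\in\Gamma_{\rm left}$. Since $h\leq\eta$ and $|\zeta|^2\leq5$,
\begin{equation*}
|z|^2=1+h\bigl(2\re\zeta+h|\zeta|^2+\eta|w|^2\bigr)\leq1+h\bigl(-\tfrac52+\eta(5+A^2)\bigr).
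\end{equation*}
We require $\eta_0(5+A^2)\leq1/2$. Then $|z|^2\leq1-2h$, and $z$ lies in the large ball.

Suppose $\zeta\in\Gamma_{\rm right}$. Then $|\zeta|\leq0.56$, and for the index $k$ found above,
\begin{equation*}
|z-a_{jk}|\leq h|\zeta-\zeta_k|+\tau|w-w_k|\leq(0.56+0.11+0.1)h<\tfrac45h.
\end{equation*}
So $z$ lies in one of the small balls.

Suppose $\zeta\in\Gamma_\pm$, and write $z=\Phi_{j\pm1}(\zeta',w')$. By \eqref{eq:frame},
\begin{align*}
1+h\zeta'=\ip{z}{\gamma_{j\pm1}}&=(1+h\zeta)(\cos\tau\mp i\kappa\sin\tau)\pm q\tau w\sin\tau\\
&=1+h(\zeta\mp i)+O(\tau^2).
\end{align*}
Thus $\zeta'=\zeta\mp i+O(\eta)$, with an absolute implied constant. By \eqref{eq:legs}, we can fix $\eta_0$ so small that $\zeta'\in T$. Moreover,
\begin{equation*}
\tau|w'|\leq|z-\gamma_{j\pm1}|\leq h|\zeta|+\tau|w|+\tau\leq2\tau,
\end{equation*}
because $|\zeta|\leq3/2$, $|w|\leq1/5$ and $h\leq\tau/4$. Hence $z\in S_{j\pm1}$.

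The hypotheses of Lemma~\ref{lem:max} are satisfied, and $S\subset\widehat K$.
\end{proof}

\subsection{Centers on a Family of Lagrangian Subspaces}
For $n\geq2$, consider
\begin{equation*}
X=\bigcup_{0\leq\theta\leq\pi/2}e^{i\theta}\RR^n.
\end{equation*}
This set contains $M=\{e^{i\theta}x:0<\theta<\pi/2,\ x\in\RR^n\setminus\{0\}\}$, a connected submanifold of dimension $n+1$. For reasons of dimension, $M$ is neither isotropic nor contained in a complex line. By Corollary~\ref{cor:1}, some finite union of disjoint balls centered in $X$ is not polynomially convex.

The extension of Khudaiberganov's theorem to arbitrary centers in $X$, proposed in the preprint \cite{Go}, therefore does not hold. The argument there normalizes a largest ball to be the unit ball. This normalization is available for a subspace, as in Section~\ref{sec:4}, but it involves a translation which need not preserve $X$.

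\begin{thebibliography}{9}

\bibitem{BF} U. Backlund and A. F\"allstr\"om, \emph{The polynomial hull of unions of convex sets in $\CC^n$}, Colloq. Math. \textbf{70} (1996), 7--11.

\bibitem{DS} J. Duval and N. Sibony, \emph{Polynomial convexity, rational convexity, and currents}, Duke Math. J. \textbf{79} (1995), 487--513.

\bibitem{Go} S. Gorai, \emph{Some observations concerning polynomial convexity}, arXiv:1909.04094.

\bibitem{Ka} E. Kallin, \emph{Polynomial convexity: the three spheres problem}, Proceedings of the Conference on Complex Analysis (Minneapolis, 1964), Springer, Berlin, 1965, 301--304.

\bibitem{Kh} G. Khudaiberganov, \emph{On the polynomial and rational convexity of the union of compact sets in $\CC^n$}, Izv. Vyssh. Uchebn. Zaved. Mat. (1987), no.~2, 70--74.

\bibitem{KK} A. M. Kytmanov and G. Khudaiberganov, \emph{Example of a non-polynomially convex compactum consisting of three nonintersecting ellipsoids}, Sibirsk. Mat. Zh. \textbf{25} (1984), no.~5, 196--198.

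\bibitem{Ne} S. Nemirovski, \emph{Finite unions of balls in $\CC^n$ are rationally convex}, Russian Math. Surveys \textbf{63} (2008), 381--382.

\bibitem{SC} M. M. Smirnov and E. M. Chirka, \emph{Polynomial convexity of some sets in $\CC^n$}, Math. Notes \textbf{50} (1991), 1151--1157.

\bibitem{St} E. L. Stout, \emph{Polynomial Convexity}, Progress in Mathematics \textbf{261}, Birkh\"auser, Boston, 2007.

\end{thebibliography}

\end{document}
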